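\documentclass{amsart}
\usepackage[british]{babel}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\Pres}[2]{\big\langle#1\;\big\vert\;#2\big\rangle}
\newcommand{\ab}[1]{#1_{\mathrm{ab}}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\defic}{def}
\DeclareMathOperator{\adef}{adef}

\begin{document}
\title[Relation gaps for some free products]{Relation gaps for the groups of
Bridson--Tweedale and Epstein}
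\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F05 (primary), 57K20, 20J05 (secondary)}

\begin{abstract}
Bridson and Tweedale proposed the free products $Q_m\ast Q_n$, where
$Q_m=\langle x,t\mid x^m,[txt^{-1},x]\rangle$, as candidates for a relation
gap. We prove that every finite presentation of $Q_m\ast Q_n$ has at least as
many relators as generators. The standard presentation therefore has a relation
gap exactly when $m$ and $n$ are coprime, and their $16$-cell complexes are
counterexamples to the $D(2)$~conjecture. The same bound holds for Epstein's
groups $(\Z/m\times\Z)\ast(\Z/n\times\Z)$. The proof rests on an analogue for
$2$-complexes of the sphere theorem.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
\noindent There are two ways to count the relations in a finite presentation
$F/R$ of a group $\Gamma$. One can ask how many elements are needed to generate
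$R$ as a normal subgroup of $F$, or how many are needed to generate the
\emph{relation module} $\ab R=R/[R,R]$ over $\Z\Gamma$. The second number never
exceeds the first, and when it is smaller the presentation has a \emph{relation
gap}. Gaps bear on the \emph{$D(2)$~conjecture}, which grew out of work of
C.~T.~C.~Wall~\cite{Wall}. This predicts that a finite $3$-complex is homotopy
equivalent to a finite $2$-complex whenever its universal cover has trivial
third homology and its own third cohomology vanishes for all local
coefficients.

The first examples appeared only in 2026. OpenAI~\cite{OpenAI} gave a
counterexample to the $D(2)$~conjecture. L.~Bartholdi, M.~Bridson, R.~Mikhailov
and J.~Nicholson~\cite{BBMN} found two-generator presentations with a relation
gap, and S.~V.~Ivanov~\cite{Ivanov} found further examples of both kinds. The
lower bounds in these papers come from the theory of one-relator groups or from
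the vanishing of a second homology group. To our knowledge they leave open the
older candidates, which are free products. For these one must exclude
presentations with \emph{three} relators, and second homology vanishes for no
non-zero finite-dimensional system of coefficients (see \S\ref{sec:lower}).

Our aim is to settle these candidates. For $m\ge2$ let
\[
P_m=\Pres{x,t}{x^m,[t,x]},\qquad Q_m=\Pres{x,t}{x^m,[txt^{-1},x]}.
\]
Bridson and M.~Tweedale~\cite{BT} showed that the relation module of the
four-generator presentation of $Q_m\ast Q_n$ is generated by three elements
when $(m+1)^m-1$ and $(n+1)^n-1$ are coprime, and they ruled out three-relator
presentations of one special form. We prove (Theorem~\ref{th:main}) that
\emph{for all $m,n\ge2$, every finite presentation of $Q_m\ast Q_n$, of
$P_m\ast P_n$ or of $P_m\ast Q_n$ has at least as many relators as generators,
and the standard presentation has a relation gap if and only if $m$ and $n$ are
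coprime}. For $r$ factors with pairwise coprime parameters we also obtain a
relation gap. Bridson and Tweedale expected its size to be $r-1$; when $r\ge3$
we prove only that it is at least~$1$.

The main tool is Theorem~\ref{th:sphere}, which is proved in
\S\ref{sec:sphere}. Like the sphere theorem for $3$-manifolds~\cite{Papa}, it
trades a singular sphere for something that behaves as though it were embedded.
Here this is a $2$-complex of positive Euler characteristic whose second
homology injects, in several characteristics at once. In \S\ref{sec:d2} we draw
the consequences for the $D(2)$~conjecture, and in \S\ref{sec:lower} we deduce
a bound that applies to all virtually free groups with torsion.

The question of the efficiency of $P_m\ast P_n$ goes back to
D.~Epstein~\cite{Epstein}; our theorem shows that these groups are inefficient
for coprime $m$ and $n$. K.~Gruenberg and P.~Linnell~\cite{GL} proved that
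their relation modules need only three generators, and W.~Mannan~\cite{Mannan}
made the generators explicit. By contrast, C.~Hog, M.~Lustig and
W.~Metzler~\cite{HLM} showed that in similar free products of finite abelian
groups a relator really can be saved.

Several ideas in the proof are borrowed. Towers of infinite cyclic covers are
due to J.~Howie~\cite{Howie} and are also the basis of~\cite{OpenAI}. Replacing
maps of complexes by sheaves, and then optimizing an Euler characteristic,
follows J.~Friedman's work on graphs~\cite{Friedman}. A theorem of
A.~Jaikin-Zapirain on free groups~\cite{Jaikin} suggested that such a linear
optimum should be attained combinatorially. The ratio that we maximize
resembles H.~Wilton's curvature invariants~\cite{Wilton}, and we treat it much
as one treats the slope of a vector bundle.

\section{Deficiency and second homology}\label{sec:background}
\noindent We keep the sign convention of~\cite{BT}. Let $F/R$ be a finite
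presentation of $\Gamma$, with $F$ free of rank $d$. Its \emph{deficiency} is
the least number of normal generators of $R$, minus $d$. Its \emph{abelianized
deficiency} is the least number of $\Z\Gamma$-generators of $\ab R$, minus $d$.
The minima over all finite presentations are written $\defic(\Gamma)$ and
$\adef(\Gamma)$. Thus $\defic(\Gamma)+1$ is the least Euler characteristic of a
finite connected $2$-complex with fundamental group $\Gamma$.

For a finite-dimensional representation $V$ of $\Gamma$ over a field, put
\[
e(\Gamma;V)=\dim H_0(\Gamma;V)-\dim H_1(\Gamma;V)+\dim H_2(\Gamma;V).
\]
The next two lemmas are standard.

\begin{lemma}\label{lem:kernel}
Let $K$ be a finite connected $2$-complex and $\pi_1K\to\Gamma$ a surjection.
The kernel of $H_2(K;V)\to H_2(\Gamma;V)$ has dimension at least
$\chi(K)\dim V-e(\Gamma;V)$, with equality if the surjection is an isomorphism.
Moreover $\defic(\Gamma)\ge\adef(\Gamma)\ge e(\Gamma;\F_p)-1$ for every
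prime~$p$.
\end{lemma}
\begin{proof}
The alternating sum of the $\dim H_i(K;V)$ is $\chi(K)\dim V$. The map to
$H_i(\Gamma;V)$ is bijective for $i=0$ and surjective for $i=1$. If
$\pi_1K=\Gamma$, it is bijective for $i=1$ and surjective for $i=2$. For the
last assertion, make the same count with an exact sequence
$(\Z\Gamma)^s\to(\Z\Gamma)^d\to\Z\Gamma\to\Z\to0$ given by $s$ generators
of~$\ab R$.
\end{proof}

\begin{lemma}\label{lem:e}
We have $e(\Gamma_1\ast\Gamma_2;V)=e(\Gamma_1;V)+e(\Gamma_2;V)-\dim V$. Also
$e(\Z;V)=0$, and $e(D;V)=\dim H_0(D;V)$ if $D$ is finite cyclic.
\end{lemma}
\begin{proof}
Use the Mayer--Vietoris sequence and the usual resolutions for cyclic groups.
\end{proof}

\section{The free products}\label{sec:examples}
\noindent Fix $r\ge2$ and integers $m_1,\dots,m_r\ge2$. For each $j$ let $G_j$
be either $P_{m_j}$ or $Q_{m_j}$, with generators $x_j,t_j$, and let
\[
\Gamma=G_1\ast\cdots\ast G_r.
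\]
The \emph{standard presentation} of $\Gamma$ is the union of the presentations
in \S\ref{sec:intro}; it has $2r$ generators and $2r$ relators. Our convention
is $[y,x]=yxy^{-1}x^{-1}$. (In~\cite{BT} the commutator relator is multiplied
by $x^{-m}$, which does not change $R$.)

\begin{theorem}\label{th:main}
We have $\defic(\Gamma)\ge2-r$. If the $m_j$ are pairwise coprime, then
$\adef(\Gamma)=1-r$ and the standard presentation has a relation gap. For
$r=2$,
\[
\defic(\Gamma)=0,\qquad
\adef(\Gamma)=\begin{cases}-1&\text{if }(m_1,m_2)=1,\\
0&\text{otherwise.}\end{cases}
\]
\end{theorem}

Each $G_j$ is an HNN~extension of a finite group $A_j$ over
$B_j=\langle x_j\rangle\cong\Z/m_j$. For $P_{m_j}$ we have $A_j=B_j$, and for
$Q_{m_j}$ we have $A_j=B_j\times t_jB_jt_j^{-1}$.

\begin{lemma}\label{lem:factor}
If $m_j$ is invertible in the ground field, then $H_2(G_j;V)=0$ and
$e(G_j;V)=\dim V^{A_j}-\dim V^{B_j}$. If it is not, and $G_j$ acts trivially,
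then $e(G_j;V)=\dim V$.
\end{lemma}
\begin{proof}
The Mayer--Vietoris sequence of the HNN~extension gives the first assertion.
It also gives $H_1(G_j;\Z)=\Z\oplus\Z/m_j$ and $H_2(G_j;\Z)=\Z/m_j$, whence the
second.
\end{proof}

\noindent In particular, if a prime $p$ divides exactly $s$ of the $m_j$, then
\begin{equation}\label{eq:modp}
\adef(\Gamma)\ge e(\Gamma;\F_p)-1=s-r.
\end{equation}

\subsection{Generating the relation module}
The following computation is modelled on Mannan's for the groups
$P_m$~\cite{Mannan}. Applied to $Q_m$, it weakens the arithmetic hypothesis
of~\cite[Propositions 3.3 and 3.4]{BT}.

\begin{proposition}\label{prop:module}
If the $m_j$ are pairwise coprime, then the relation module of the standard
presentation is generated by $r+1$ elements.
\end{proposition}
\begin{proof}
Let $a_j,c_j\in\ab R$ be the classes of the power relator and the commutator
relator of $G_j$, and put $u_j=a_j-(x_j-1)c_j$. Drop the index, write the
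commutator as $[y,x]$, and let $\Sigma=1+x+\dots+x^{m-1}$. We have $xa=a$, and
raising $yxy^{-1}=[y,x]x$ to the power $m$ gives $\Sigma c=(y-1)a$.

Now work modulo $\Z\Gamma u$. Here $a=(x-1)c$, so $ma=\Sigma a=0$. Since
$\Sigma-m$ is a multiple of $x-1$, we also have $mc\in\Z\Gamma a$, and so
$m^2c=0$. Hence the quotient of $\ab R$ by $u_1,\dots,u_r$ is generated by
elements $c_1,\dots,c_r$ of pairwise coprime orders, and therefore by their
sum.
\end{proof}

\subsection{A sphere theorem}
Let $Y$ be a finite connected $2$-complex, let $\pi_1Y\to\Delta$ be a
surjection onto a finite group, and let $X\to Y$ be the corresponding cover.
Given a map $W\to Y$, we write $\widehat W\to W$ for the induced cover. We call
the map \emph{$p$-pure} if $H_2(W;V)\to H_2(Y;V)$ is injective for every
$\F_p\Delta$-module $V$. For example, the inclusion of a subcomplex is $p$-pure
for all $p$.

\begin{theorem}\label{th:sphere}
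Let $\Pi$ be a finite set of primes, and suppose that the Hurewicz map
$\pi_2X\to H_2(X;\F_\ell)$ is non-zero for some $\ell\in\Pi$. Then there are a
finite connected $2$-complex $W$ with $\chi(W)\ge1$ and a map $W\to Y$ such
that:
\begin{enumerate}
\item for some $p\in\Pi$, the map is $p$-pure and
$H_2(\widehat W;\F_p)\ne0$;
\item if $\pi_1W$ has non-trivial image in $\Delta$, then the map is $q$-pure
for every $q\in\Pi$.
\end{enumerate}
\end{theorem}

\subsection{Excluding small presentations}
We assume Theorem~\ref{th:sphere} for the rest of this section.

\begin{proposition}\label{prop:lower}
Every finite connected $2$-complex $Y$ with $\pi_1Y=\Gamma$ has
$\chi(Y)\ge3-r$.
\end{proposition}
\begin{proof}
Suppose not. By~\eqref{eq:modp}, $\chi(Y)=2-r$ and the $m_j$ are pairwise
coprime. Lemmas~\ref{lem:kernel} and~\ref{lem:e} give
\begin{equation}\label{eq:spherical}
\dim\ker\big(H_2(Y;V)\to H_2(\Gamma;V)\big)=\dim V-\sum_je(G_j;V).
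\end{equation}

We choose a finite quotient $\Delta_j$ of $G_j$ in which $A_j$ embeds. For
$P_{m_j}$ we take $A_j$, killing $t_j$. For $Q_{m_j}$ we take $A_j\rtimes\Z/2$,
with $t_j$ interchanging the factors of $A_j$. Let $\Delta=\prod\Delta_j$, and
let $\Pi$ consist of the primes dividing $m_1\cdots m_r$.

The group $\Gamma$ acts on a tree whose vertex stabilizers are the conjugates
of the $A_j$ and whose edge stabilizers are trivial or conjugate to some $B_j$.
So $\pi_1X$ is free, and every class in $H_2(X;\Z)$ is spherical. This homology
group is non-zero, by~\eqref{eq:spherical} with $V=\Q\Delta$, and a primitive
cycle remains non-zero modulo every prime. Theorem~\ref{th:sphere} therefore
provides $W\to Y$ and $p$. Let $\Lambda\le\Gamma$ be the image of $\pi_1W$.

\smallskip\noindent\emph{Step 1: $\Lambda$ has torsion.}
Otherwise $\Lambda$ is free. If it is trivial, then $\widehat W$ is a union of
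copies of $W$. If it is not, then $H_1(W;\F_p)\ne0$, while $\chi(W)\ge1$. In
both cases $H_2(W;\F_p)\ne0$. This group injects into $H_2(Y;\F_p)$, which
by~\eqref{eq:spherical} injects into $H_2(\Gamma;\F_p)$. But the composite
factors through $H_2(\Lambda;\F_p)=0$, a contradiction.

It follows that $\Lambda$ has non-trivial image in $\Delta$, so $W\to Y$ is
$q$-pure for all $q\in\Pi$. Let $\alpha\colon\Gamma\to\prod B_j$ be the
homomorphism that kills the $t_j$ and is the identity on each $B_j$. It factors
through $\Delta$.

\smallskip\noindent\emph{Step 2: $\alpha(\Lambda)\ne1$.}
The kernel of $\alpha$ meets each $B_j$ trivially and each $A_j$ in a cyclic
group. So if $\alpha(\Lambda)=1$, then $\Lambda$ is a free product of finitely
many cyclic groups. By Step~1 one of them, $D$ say, is non-trivial and
conjugate into some $A_j$. Choose $i\ne j$ and a prime $q\mid m_i$, and let
$V=\F_q\Delta_j$, of dimension $d$. By Lemma~\ref{lem:e},
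$e(\Lambda;V)\le e(D;V)\le d/2$. So the kernel of $H_2(W;V)\to H_2(\Lambda;V)$
has dimension at least $d/2$. By purity it embeds in the kernel
in~\eqref{eq:spherical}. But Lemma~\ref{lem:factor} shows that the latter has
dimension $d/m_j-d/|A_j|<d/2$.

\smallskip\noindent\emph{Step 3: the contradiction.}
By Step~2 we can choose primes $p_j\mid m_j$ so that $\Lambda$ has non-trivial
image in the cyclic group $\prod C_j$, where $C_j$ is the Sylow $p_j$-subgroup
of $B_j$. Let $\rho$ be a faithful complex character of $\prod C_j$. Killing
the $t_j$ and projecting $B_j$ to $C_j$ retracts $\Gamma$ onto
$\Gamma_0=C_1\ast\cdots\ast C_r$. The image $\Lambda_0$ of $\Lambda$ in
$\Gamma_0$ is a free product of, say, $n$ non-trivial cyclic groups, each
infinite or conjugate into some $C_j$. By Lemma~\ref{lem:e},
$e(\Lambda_0;\C_\rho)=1-n$. Lemma~\ref{lem:kernel} and~\eqref{eq:spherical}
now give
\begin{equation}\label{eq:ranks}
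\dim H_2(W;\C_\rho)\ge n\ge1,\qquad \dim H_2(Y;\C_\rho)=1.
\end{equation}

Fix $j$. Let $\cO$ be the localization of $\Z[\im\rho]$ at a prime above $p_j$.
This is a discrete valuation ring on which $\Gamma$ acts through $\rho$.
Purity, applied to its residue field, shows that primitive cycles in
$H_2(W;\cO)$ have primitive images in $H_2(Y;\cO)$. By~\eqref{eq:ranks}, the
map between these free modules is therefore an isomorphism, and $n=1$. It also
follows that the composite
\[
H_2(W;\cO)\to H_2(Y;\cO)\to H_2(\Gamma;\cO)\to H_2(\Gamma_0;\cO)
\]
is onto. Its target contains $H_2(C_j;\cO)=\cO/(1-\xi)$, where $\xi\ne1$ is a
root of unity of $p_j$-power order, and so is non-zero. Hence
$H_2(\Lambda_0;\cO)\ne0$, which forces one of the free factors of $\Lambda_0$
to be a $p_j$-group. This holds for every $j$, so $n\ge r\ge2$, a
contradiction.
\end{proof}

Theorem~\ref{th:main} follows from Propositions~\ref{prop:module}
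and~\ref{prop:lower}, inequality~\eqref{eq:modp}, and the fact that the
standard presentation has as many relators as generators.

\section{Proof of the sphere theorem}\label{sec:sphere}
\noindent We may replace $Y$ by a homotopy equivalent simplicial $2$-complex,
so that $X$ is simplicial and $\Delta$ permutes its simplices freely. The plan
is to maximize the ratio of Euler characteristic to size over a class of
sheaves on $X$, and to show that the maximum is attained by a complex. A
complex, unlike a sheaf, can be carried from one characteristic to another.
Until \S\ref{sec:compare} we work over a fixed uncountable algebraically closed
field $k$, and we put $b=\dim H_2(X;k)$.

\subsection{Sheaves and towers}
A \emph{sheaf} $M$ on a finite simplicial $2$-complex (strictly, a cellular
cosheaf) assigns a finite-dimensional space $M(\sigma)$ to each simplex, and a
linear map $M(\sigma)\to M(\tau)$, $x\mapsto x|_\tau$, to each face
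$\tau\subseteq\sigma$, functorially. Sheaves are the finite-dimensional modules
over an incidence algebra, and the length of $M$ is $|M|=\sum\dim M(\sigma)$.

The spaces $C_i(M)=\bigoplus_{\dim\sigma=i}M(\sigma)$ form a chain complex,
with homology $H_i(M)$ and Euler characteristic $\chi(M)$. Both $\chi$ and
length are additive on short exact sequences, $H_2$ is left exact, and $H_0$ is
right exact. Writing $k$ also for the constant sheaf, we have
$\Hom(M,k)=H_0(M)^*$.

\begin{definition}
A sheaf lies in $\cF$ if each of its non-zero subsheaves has $H_0\ne0$. It lies
in $\cT$ if each of its non-zero quotients has $H_2\ne0$. It is
\emph{admissible} if it lies in both.
\end{definition}

\begin{lemma}\label{lem:torsion}\leavevmode
\begin{enumerate}
\item $\cF$ is closed under subsheaves and extensions, and $\cT$ under
quotients and extensions. A sheaf lies in $\cF$ if and only if it has a
filtration whose factors embed in $k$, and then its maps $x\mapsto x|_\tau$ are
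injective.
\item Each $M$ has a smallest subsheaf $M^t$ with $H_2(M/M^t)=0$. It lies in
$\cT$, satisfies $H_2(M^t)=H_2(M)$, and contains the image of every map to $M$
from a member of $\cT$.
\item Each $M$ has a largest subsheaf $M^0$ with $H_0(M^0)=0$. It is killed by
every map from $M$ to a member of $\cF$, and $M/M^0\in\cF$.
\end{enumerate}
\end{lemma}
\begin{proof}
The condition $H_2=0$ passes to subsheaves and extensions, and the condition
$H_0=0$ passes to quotients and extensions. This gives (2), (3) and the closure
properties. For the filtration, note that $k\in\cF$ and that a non-zero member
of $\cF$ has a non-zero map to $k$, and induct on length. Injectivity of the
structure maps holds in $k$ and passes to subsheaves and extensions.
\end{proof}

A \emph{tower} is a composite $f\colon U=U_n\to\dots\to U_0=X$ in which each
$U_{i+1}$ is a finite connected subcomplex of a $\Z$-cover of $U_i$. We allow
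disconnected covers, so inclusions of connected subcomplexes are permitted. For
a sheaf $N$ on $U$, put $(f_*N)(\sigma)=\bigoplus_{f(\sigma')=\sigma}N(\sigma')$.
The functor $f_*$ is exact and faithful, and it preserves length and homology.
We write $[U]=f_*k$, and $|U|$ for the number of simplices of $U$. The
\emph{augmentation} $[U]\to k$ sums the coordinates; it induces
$H_*(U;k)\to H_*(X;k)$.

\begin{lemma}\label{lem:tower}
Let $U$ and $U'$ be towers.
\begin{enumerate}
\item $[U]\in\cF$, and so $[U]^t$ is admissible.
\item If the augmentation is non-zero on $[U]^t$, then $\chi([U]/[U]^t)\le0$.
\item If $\Hom([U],[U'])\ne0$, then there is a simplicial map $U\to U'$
over~$X$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) It is enough to show that $q_*$ preserves $\cF$ when $q$ is a single step
of a tower. By Lemma~\ref{lem:torsion}(1) we need only consider $q_*k$. This is
a subsheaf of the infinite-dimensional sheaf $L$ spanned by all the simplices
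of the cover. The spaces $L(\sigma)$ are free of rank one over
$k[\delta^{\pm1}]$, where $\delta$ generates the deck group. The filtration
$(\delta-1)^iL$ has factors $k$ and intersection zero, so it induces a finite
filtration of $q_*k$ of the required kind.

(2) Since $H_0([U])=k$, the quotient has $H_0=H_2=0$.

(3) The fibres of a $\Z$-cover are totally ordered. Order the fibres of
$U'\to X$ lexicographically; then passing to a face is strictly increasing.
Given a non-zero $g\colon[U]\to[U']$ and simplices $\tau\subset\sigma$ of $U$,
passing to a face therefore carries the support of the vector $g(\sigma)$
bijectively, and in order, to that of $g(\tau)$. As $U$ is connected, none of
these supports is empty. Send each $\sigma$ to the largest element in the
support of $g(\sigma)$.
\end{proof}

\subsection{Sheaves of greatest slope}
\begin{lemma}\label{lem:split}
Let $M$ be admissible, let $N\in\cF$, and suppose that $g\colon M\to N$ is not
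injective on $H_2$. Then there are subsheaves $0\ne K\subseteq K'\subseteq\ker
g$ such that $K$ and $M/K'$ are admissible and $\chi(K'/K)\le0$.
\end{lemma}
\begin{proof}
Let $K=(\ker g)^t$, which is non-zero because $H_2(\ker g)\ne0$. Define $K'$ by
$K'/K=(M/K)^0$. By Lemma~\ref{lem:torsion}, $K$ and $M/K'$ are admissible and
$K'\subseteq\ker g$. Thus $K'/K$ embeds in $(\ker g)/K$, so it has $H_2=0$ as
well as $H_0=0$.
\end{proof}

The \emph{slope} of a sheaf $M\ne0$ is $\chi(M)/|M|$. Assume until
\S\ref{sec:compare} that some admissible sheaf on $X$ has positive slope, and
let $\mu$ be the supremum of the slopes of admissible sheaves. The additive
function $\theta(M)=\chi(M)-\mu|M|$ is then at most zero on admissible sheaves.

\begin{definition}
An admissible sheaf $M$ is \emph{extremal} if $\theta(M)=0$. It is \emph{tight}
if $M\ne0$ and every non-zero map from $M$ to a member of $\cF$ is injective on
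$H_2$. A tight extremal sheaf is \emph{terminal} if every non-zero map from it
to a tight extremal sheaf is an isomorphism.
\end{definition}

\noindent An extension of extremal sheaves is extremal.

\begin{lemma}\label{lem:extremal}\leavevmode
\begin{enumerate}
\item Tight extremal sheaves exist, and have length at most $2b/\mu$.
\item Every extremal sheaf has a filtration with tight extremal factors.
\item Every map from an extremal sheaf to $k$ factors through an extremal
quotient $\overline M$ for which $H_2(\overline M)\to H_2(X;k)$ is injective.
\item Every non-zero extremal sheaf has a non-zero map to a terminal sheaf.
\item If $S$ is terminal, then $\End(S)=k$, and every non-zero map from $S$ to
an extremal sheaf is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $M$ is admissible of positive slope but not tight, then one of the
sheaves $K$, $M/K'$ from Lemma~\ref{lem:split} has slope at least that of $M$,
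and both are shorter. So $\mu$ is the supremum over tight sheaves. For tight
$M$, the spaces $\Hom(M,k)$ and $H_2(M)$ are non-zero, and their pairing into
$H_2(X;k)$ is non-zero on every pair of non-zero elements. Each therefore has
dimension at most $b$, and $\chi(M)\le2b$. So only finitely many slopes above
$\mu/2$ occur among tight sheaves, and (1) follows.

(2), (3) Suppose that $M$ in Lemma~\ref{lem:split} is extremal. In the sum
\[
0=\theta(K)+\theta(K'/K)+\theta(M/K')
\]
no term is positive, and the middle one is negative unless $K'=K$. So $K$ and
$M/K$ are extremal. Both statements follow by induction on length.

(4) By (2) we may start from a tight extremal sheaf. Non-zero maps between
tight sheaves are injective on $H_2$, so their composites are non-zero. In
particular, tight sheaves are indecomposable. The Harada--Sai lemma~\cite{HS}
says that a composite of $2^n-1$ non-isomorphisms between indecomposable
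modules of length at most $n$ is zero. So by (1), any chain of non-zero
non-isomorphisms between tight extremal sheaves must stop.

(5) The ring $\End(S)$ is a finite-dimensional division algebra over $k$. A
non-zero map from $S$ to an extremal sheaf induces a non-zero map to one of the
factors in (2), and this is an isomorphism.
\end{proof}

\begin{lemma}\label{lem:sums}
Let $M$ be a direct sum of terminal sheaves. If $\phi\colon M\to k$ is non-zero
on every terminal subsheaf of $M$, then it is injective on $H_2$. In
particular, for terminal $S$ the natural map
$\Hom(S,k)\otimes H_2(S)\to H_2(X;k)$ is injective.
\end{lemma}
\begin{proof}
We claim that the kernel of any surjection from $M$ to an extremal sheaf
$\overline M$ is a direct sum of terminal sheaves. If $\overline M\ne0$, choose
a surjection $\overline M\to S'$ onto a tight extremal sheaf, with extremal
kernel $\overline M{}'$. Some summand of $M$ maps non-trivially to $S'$, hence
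isomorphically. So the kernel $M'$ of $M\to S'$ is isomorphic to the sum of the
other summands. The claim follows by induction, applied to
$M'\to\overline M{}'$.

Now take $\overline M$ as in Lemma~\ref{lem:extremal}(3). The kernel of
$M\to\overline M$ is killed by $\phi$, so by the claim it is zero. For the last
assertion, use the map $S^n\to k$ given by a basis of $\Hom(S,k)$; since
$\End(S)=k$, it satisfies the hypothesis.
\end{proof}

\subsection{Twisting by characters}
Let $N$ be a sheaf on a finite connected simplicial $2$-complex $U$. Order the
vertices and choose a maximal tree. Let $B$ be the torus of labellings
$\lambda=(\lambda_{uv})_{u<v}$ of the edges by elements of $k^*$, with label
$1$ on the tree. For $\tau\subseteq\sigma$ with first vertices $v$ and $u$
respectively, put $\lambda_{\sigma\tau}=\lambda_{uv}$, where $\lambda_{uu}=1$.
Multiplying each structure map of $N$ by $\lambda_{\sigma\tau}$ gives maps
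$\partial_i^\lambda\colon C_i(N)\to C_{i-1}(N)$. For a triangle $\sigma$ with
vertices $u<v<w$ and $x\in N(\sigma)$,
\begin{equation}\label{eq:curvature}
\partial_1^\lambda\partial_2^\lambda x=c_\sigma(\lambda)\,x|_w,\qquad
\text{where }c_\sigma(\lambda)=\lambda_{uv}\lambda_{vw}-\lambda_{uw}.
\end{equation}
The common zero set of the $c_\sigma$ is the algebraic group
$T=\Hom(\pi_1U,k^*)$. For $\lambda\in T$ the new structure maps define a
sheaf~$N^\lambda$.

\begin{lemma}\label{lem:curve}
Suppose that $H_0(N)$ and $H_2(N)$ are non-zero, that
$\Hom(N,k)\otimes H_2(N)\to H_2(U;k)$ is injective, and that
$\chi(N)>\max\{0,\chi(U)\}$. Then $T$ contains an irreducible curve through $1$
on which $H_0(N^\lambda)$ and $H_2(N^\lambda)$ are everywhere non-zero.
\end{lemma}
\begin{proof}
Write $h_i=\dim H_i(N)$, and let $n$ be the number of triangles, so that
$\dim B-n=1-\chi(U)$. By row and column operations over the local ring of $B$
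at $1$, we can choose bases in which
\[
\partial_2^\lambda=\begin{pmatrix}I&0\\0&A\\0&A'\end{pmatrix},\quad
\partial_1^\lambda=\begin{pmatrix}D'&0&I\\D''&D&0\end{pmatrix},\quad
\partial_1^\lambda\partial_2^\lambda=
\begin{pmatrix}D'&A'\\D''&DA\end{pmatrix}.
\]
Here $A$ is $h_1\times h_2$, $D$ is $h_0\times h_1$, and all blocks other than
the identities vanish at $1$. For $\lambda\in T$ near $1$ the product is zero,
so $H_2(N^\lambda)=\ker A$ and $H_0(N^\lambda)=\coker D$.

By~\eqref{eq:curvature}, each entry of $DA$ is a combination of the $c_\sigma$.
The rows and columns of $DA$ correspond to bases $\{\phi\}$ of $\Hom(N,k)$ and
$\{\zeta\}$ of $H_2(N)$. At $\lambda=1$, the coefficient of $c_\sigma$ in the
entry $(\phi,\zeta)$ is the coefficient of $\sigma$ in the cycle $\phi_*\zeta$.
These $h_0h_2$ cycles are linearly independent by hypothesis. So near $1$, the
set $T$ is defined by $DA=0$ together with $n-h_0h_2$ further equations.

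Let $0\le a_0\le h_0$ and $0\le a_2\le h_2$, with $a_0+a_2=\chi(N)$. Put
$r_i=h_i-a_i$, so that $r_0+r_2=h_1$. In the affine space of all pairs $(A,D)$,
let $Z$ be the closure of the set where $\im A=\ker D$ and this subspace has
dimension $r_2$. Then $Z$ is an irreducible cone of dimension
$r_0r_2+r_2h_2+r_0h_0$, that is, of codimension $h_0h_2-a_0a_2$. As the ambient
space is smooth, the preimage of $Z$ in $B$ has at most this codimension at
$1$. Imposing the further equations, we find that the closed set
\[
T(a_0,a_2)=\{\lambda\in T:\dim H_0(N^\lambda)\ge a_0,\
\dim H_2(N^\lambda)\ge a_2\}
\]
has dimension at least $1-\chi(U)+a_0a_2$ at $1$.

We must show that $T(1,1)$ has positive dimension at $1$. If $\chi(N)\ge2$, we
can take $a_0,a_2\ge1$. Then $a_0a_2\ge\chi(N)-1$, and we are done. If
$\chi(N)=1$, then $T(1,0)$ and $T(0,1)$ both have positive dimension at $1$.
They cover $T$, so one of them contains its identity component, and near $1$
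the other coincides with $T(1,1)$.
\end{proof}

\begin{lemma}\label{lem:rigid}
Let $f\colon U\to X$ be a tower, and suppose that $S=f_*N$ is terminal. Let
$C\subseteq T$ be a curve as in the conclusion of Lemma~\ref{lem:curve}. Then
$N^\lambda\cong N$ for all but finitely many $\lambda\in C$.
\end{lemma}
\begin{proof}
Let $\cO$ be the local ring of the normalization of $C$ at a point over $1$,
with uniformizer $s$. The family $f_*N^\lambda$ defines a sheaf $M$ of free
$\cO$-modules on $X$, with $M/sM=S$. Each $M_n=M/s^nM$ is an iterated extension
of $S$, and so is extremal. By the choice of $C$, both $H_0(M)$ and $H_2(M)$
have positive rank. Hence $\dim\Hom(M_n,k)\ge n$, and there is a cycle
$\zeta\in H_2(M)$ that is non-zero modulo $s$.

Given $d$, take $n>db$. There is then a non-zero map $M_n\to k$ that kills
$\zeta,s\zeta,\dots,s^{d-1}\zeta$. By Lemma~\ref{lem:extremal}(2) and (3),
these cycles are also killed by a surjection $g$ from $M_n$ to a tight extremal
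sheaf $S'$. Let $j$ be greatest with $gs^j\ne0$. Then $gs^j$ induces a non-zero
map $S\to S'$, which must be an isomorphism. So $g(s^j\zeta)\ne0$, and
$j\ge d$. Identifying $S'$ with $S$, we obtain an $\cO$-linear map
\[
M\to S\otimes_k\cO/(s^n),\qquad x\mapsto\sum_{i<n}g(s^ix)\otimes s^{n-1-i},
\]
that is not annihilated by $s^d$.

Now the $\cO$-linear maps $M\to S\otimes_k\cO/(s^n)$ are the solutions modulo
$s^n$ of a fixed finite system of homogeneous linear equations over $\cO$. If
this system had no non-zero solution over $\cO$, its Smith normal form would
give a power of $s$ annihilating all the solutions for all $n$. Since $d$ was
arbitrary, there is a non-zero map $M\to S\otimes_k\cO$. After dividing by a
power of $s$, it is non-zero modulo $s$, and so is an isomorphism by
Lemma~\ref{lem:extremal}(5). Thus $f_*N^\lambda\cong f_*N$ for all but finitely
many $\lambda\in C$.

We lift this isomorphism up the tower one step at a time, as for graded
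modules~\cite{GG}. Let $q$ be one of the $\Z$-covers, with deck generator
$\delta$. Let $E$ and $E'$ be the direct images of $N$ and $N^\lambda$ on it,
and suppose that $q_*E'\cong q_*E$. Direct images are faithful, so
$\End(q_*E)=k$. Hence
\[
\Hom(q_*E',q_*E)=\bigoplus_{i\in\Z}\Hom(E',\delta^i_*E)
\]
is one-dimensional, and $E'\cong\delta^i_*E$ for some $i$. As $E$ and $E'$ have
the same finite support, $i=0$.
\end{proof}

\begin{proposition}\label{prop:realize}
Every terminal sheaf $S$ is isomorphic to $[U]$ for some tower $U$.
\end{proposition}
\begin{proof}
Since $S$ has injective structure maps and is indecomposable, any sheaf with
direct image $S$ has as its support a connected subcomplex with at most $|S|$
simplices. Among the towers $f\colon U\to X$ that carry a sheaf $N$ with
support $U$ and $f_*N\cong S$, choose one with $|U|$ greatest.

Suppose that $\chi(U)<\chi(S)$. The map in Lemma~\ref{lem:sums} factors through
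$H_2(U;k)$, so Lemmas~\ref{lem:curve} and~\ref{lem:rigid} apply. As $k$ is
uncountable, they give a character $\lambda$ of infinite order and an
isomorphism $\psi\colon N^\lambda\to N$. Regard $\psi$ as a family of
automorphisms $\psi_\sigma$ of the spaces $N(\sigma)$. The map
$x\mapsto x|_\tau$ carries the generalized $a$-eigenspace of $\psi_\sigma$ into
the generalized $(a/\lambda_{\sigma\tau})$-eigenspace of $\psi_\tau$.

The labels and eigenvalues generate a finitely generated subgroup of $k^*$.
Choose a homomorphism $\nu$ from this subgroup to $\Z$ that is non-zero on
$\lambda(\pi_1U)$. Form the $\Z$-cover of $U$ with simplices $(\sigma,i)$, the
faces of $(\sigma,i)$ being the $(\tau,i-\nu(\lambda_{\sigma\tau}))$. This
cover has no section. Let $N'(\sigma,i)$ be the sum of the generalized
$a$-eigenspaces of $\psi_\sigma$ with $\nu(a)=i$. Then $N'$ is a sheaf with
direct image $N$. Its support maps onto $U$, and cannot do so bijectively. This
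contradicts the choice of $U$.

So $\chi(U)\ge\chi(S)$ and $|U|\le|S|$, whence $\theta([U])\ge0$. A non-zero
map $N\to k$ gives a map $g\colon S\to[U]$ whose composite with the
augmentation is non-zero. Its image lies in $[U]^t$. By
Lemma~\ref{lem:tower}, $\theta([U]^t)\le0$ and $\chi([U]/[U]^t)\le0$. It
follows that $[U]=[U]^t$ is extremal and that $|U|=|S|$. By
Lemma~\ref{lem:extremal}(5), $g$ is injective, and so it is an isomorphism.
\end{proof}

\subsection{Comparing characteristics}\label{sec:compare}
\begin{proof}[Proof of Theorem~\ref{th:sphere}]
For each $p\in\Pi$ fix an uncountable algebraically closed field $k_p$ of
characteristic $p$. Let $\mu_p$ be the greatest slope of an admissible sheaf
over $k_p$, or $0$ if none has positive slope. Put $\mu=\max\mu_p$.

We first check that $\mu>0$. Take a simplicial map from a triangulated sphere
to $X$ that is non-zero in $H_2(X;\F_\ell)$. Lift it to a surjection onto a
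tower $U$, with $|U|$ as large as possible. Then $H^1(U;\Z)=0$, since otherwise
the sphere would lift to a connected $\Z$-cover of $U$ with a larger image. So
$\chi(U)\ge1$. Over $k_\ell$ the augmentation is non-zero on
$H_2([U]^t)=H_2([U])$, and so $\chi([U]^t)\ge1$ by Lemma~\ref{lem:tower}. Thus
$\mu_\ell>0$.

Let $\mathscr U$ be the set of towers $U$, up to isomorphism over $X$, such
that $[U]$ is terminal over $k_p$ for some $p$ with $\mu_p=\mu$. By
Lemma~\ref{lem:extremal} and Proposition~\ref{prop:realize}, this set is finite
and non-empty. It is permuted by $\Delta$. Since $\End([U])=k_p$, the only
simplicial self-map of $U\in\mathscr U$ over $X$ is the identity. So the
existence of a map $U\to U'$ over $X$ defines a partial order $U\le U'$ on
$\mathscr U$.

Choose a maximal element $U$, and let $\Delta'$ be its stabilizer. Each element
of $\Delta'$ lifts uniquely to $U$, so $\Delta'$ acts freely on $U$. Put
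$W=U/\Delta'$, with its map to $X/\Delta=Y$. Then $\chi(W)=\mu|U|/|\Delta'|$ is
positive. The cover $\widehat W$ is the disjoint union of the distinct
translates $gU$, and the image of $\pi_1W$ in $\Delta$ is conjugate to
$\Delta'$.

Let $p$ be any prime with $\mu_p=\mu$ for which $[U]$ is terminal. Then
$H_2(U;k_p)\ne0$. By Lemma~\ref{lem:tower}(3), the summands $[gU]$ of
$\bigoplus_{g\Delta'}[gU]$ are pairwise non-isomorphic, so they are its only
terminal subsheaves. By Lemma~\ref{lem:sums},
$H_2(\widehat W;\F_p)\to H_2(X;\F_p)$ is injective. The chain groups of
$\widehat W$ and $X$ are free $\F_p\Delta$-modules, so the norm identifies
$H_2(W;V)$ naturally with $(H_2(\widehat W;\F_p)\otimes V)^\Delta$, and
likewise for $Y$. Hence $W\to Y$ is $p$-pure. This proves (1).

Finally, suppose that $\Delta'\ne1$, let $q\in\Pi$, and work over $k_q$. Put
$L=[U]/[U]^t$. Since $[U]^t$ is canonical, $\dim L(\sigma)$ is constant on
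$\Delta'$-orbits, and so $|\Delta'|$ divides $\chi(L)$. But
$\chi(L)\le\dim H_0(L)\le1$, so $\chi(L)\le0$. The admissible sheaf $[U]^t$
therefore has slope at least $\mu$, and greater than $\mu$ if $L\ne0$. We
conclude that $\mu_q=\mu$ and that $[U]$ is extremal over $k_q$. By
Lemma~\ref{lem:extremal}(4), Proposition~\ref{prop:realize} and
Lemma~\ref{lem:tower}(3), $U$ maps to a tower $U'$ for which $[U']$ is terminal
over $k_q$. By maximality $U\cong U'$. So the previous paragraph applies to
$q$, and (2) follows.
\end{proof}

\section{Counterexamples to the $D(2)$~conjecture}\label{sec:d2}
\noindent In~\cite[\S4]{BT}, a finite $3$-complex with $16$ cells is built from
three generators of the relation module of $Q_m\ast Q_n$. It has that
fundamental group and Euler characteristic $0$, and it satisfies the hypothesis
of the $D(2)$~conjecture. By Proposition~\ref{prop:lower}, it is a
counterexample. The same idea, which is due to M.~Dyer (see~\cite{Harlander}),
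gives examples for all our groups; when $r=2$ they have ten cells.

\begin{proposition}
Let $\Gamma$ be as in \S\ref{sec:examples}, with the $m_j$ pairwise coprime.
One can attach $r-1$ three-cells to the standard presentation complex $K$ so as
to obtain a counterexample to the $D(2)$~conjecture.
\end{proposition}
\begin{proof}
Let $\hat a_j,\hat c_j$ be the basis of $C_2(\widetilde K)$ given by the
relators. The $r+1$ elements $\hat a_j-(x_j-1)\hat c_j$ and $\sum\hat c_j$,
together with $\hat c_2,\dots,\hat c_r$, form another basis. By the proof of
Proposition~\ref{prop:module}, the boundaries of the first $r+1$ generate
$\im\partial_2=\ab R$. So for each $j\ge2$ we can subtract a combination of
them from $\hat c_j$ to obtain a cycle. Attach $3$-cells along the
corresponding elements of $\pi_2K$. In the resulting complex $\partial_3$ is
split injective, so the hypothesis of the conjecture holds. The Euler
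characteristic is $2-r$, and Proposition~\ref{prop:lower} applies.
\end{proof}

\section{Concerning other lower bounds}\label{sec:lower}
\noindent We first justify the remark on vanishing made in \S\ref{sec:intro}.
Each $G_j$ maps onto $\Z$, so the Wang sequence gives
$\dim H_1(G_j;V)\ge\dim H_0(G_j;V)$ for every finite-dimensional $V$. Hence
$\dim H_1(\Gamma;V)-\dim H_0(\Gamma;V)\ge(r-1)\dim V$. A $2$-complex $Y$ with
group $\Gamma$ and Euler characteristic $2-r$ would therefore have
$\dim H_2(Y;V)\ge\dim V$. So no criterion that requires this group to vanish
could exclude $Y$, even after passing to a finite cover.

Theorem~\ref{th:sphere} also gives a bound that makes no reference to free
products.

\begin{proposition}
Let $X\to Y$ be a regular cover of degree $n$ between finite connected
$2$-complexes. If $\pi_2X\to H_2(X;\F_p)$ is non-zero, then
$\dim H_2(X;\F_p)\ge n/2$. In particular, if $G=\pi_1Y$ is virtually free and
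has torsion, then $\chi(Y)\ge\chi(G)+\frac12$, where $\chi(G)$ is the rational
Euler characteristic.
\end{proposition}
\begin{proof}
Take $\Pi=\{p\}$, so that $0\ne H_2(\widehat W;\F_p)\subseteq H_2(X;\F_p)$.
If $\widehat W$ has $n$ components, then each contributes to this subspace.
Otherwise it has at most $n/2$ components, and $\chi(\widehat W)\ge n$ gives
the bound.

For the second assertion, choose $X$ with free fundamental group. It is then
homotopy equivalent to a wedge of circles and
$2$-spheres~\cite[Proposition~3.3]{Wall}, and the number of spheres is
$n(\chi(Y)-\chi(G))$. This is non-zero, because $G$ has torsion and so $Y$ is
not aspherical.
\end{proof}

The bound is attained by the projective plane. It shows that an HNN~extension
of a finite group over a subgroup of order two has no presentation with fewer
relators than generators. This covers Ivanov's main example. It also covers his
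group $G_1$, for which the question is left open in~\cite[Theorem~C]{Ivanov}
and is reduced there to Whitehead's asphericity conjecture (on which
see~\cite{Whitehead}).

For $r\ge3$ our results leave $2-r\le\defic(\Gamma)\le0$, and we expect the
upper bound to be the true value. The obstacle is Step~1 of
Proposition~\ref{prop:lower}. Once $Y$ has a relator to spare, the complex $W$
may have trivial image in $\Gamma$. One would like to collapse it and repeat
the argument, but $W$ need not be a subcomplex of $Y$, and we do not know how
to carry out this step.

\end{document}
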